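\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{On the Classes of Graphs\\ with Bounded Chromatic Roots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A class of graphs is hereditary if it is closed under taking induced subgraphs. We prove that the complex chromatic roots of a hereditary class are bounded if and only if, for some constant $C$, each $n$-vertex member has at most $C^\ell n$ induced cycles of each length $\ell\ge3$. We also prove that a graph with a sufficiently large chromatic root has an induced subgraph that is either $K_k$ or a generalized theta graph with $k$ paths of equal length. If all $k$-ary theta graphs are excluded as subgraphs, then the chromatic roots are $O(k^2/\log k)$, and this order is attained. Finally, for all sufficiently large $k$, we prove the conjecture of Brown, Hickman, Sokal and Wagner that $K_{2,k+1}$ maximizes $|z-1|$ over the chromatic roots $z$ of all graphs of corank $k$.
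\end{abstract}

\section{Introduction}

Let $G$ be a finite simple graph and let $\pi(G,z)$ be its {\em chromatic polynomial}, which at positive integers $z$ counts proper colorings with $z$ colors. The complex zeros of $\pi(G,z)$ are the {\em chromatic roots} of $G$, and we measure their size by
\[
 \rho(G)=\max\{|z-1|:\ \pi(G,z)=0\}.
\]
A uniform bound on $\rho$ over a family of graphs means that the large-$z$ expansions of $\log\pi(G,z)$ have a common domain of convergence. In physical terms, the zero-temperature Potts antiferromagnet on these graphs has no phase transition at large $|z|$. Which families admit such a bound? The basic sufficient condition is bounded degree:

\begin{theorem}[Sokal \cite{Sokal}]
All chromatic roots of a graph of maximum degree $\Delta\ge1$ satisfy $|z|<7.963907\,\Delta$.
\end{theorem}

\noindent
Bencs and Regts \cite{BR} have lowered the constant to $4.25$. Bounded degree is far from necessary, as trees and wheels show. On the other hand, very sparse graphs can have large roots. A {\em $k$-ary (generalized) theta graph} is a union of $k$ internally disjoint paths with the same two ends. We write $\Theta^{(s,k)}$ for the one whose paths all have length $s$, so that $\Theta^{(2,k)}=K_{2,k}$.

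\begin{theorem}[Brown, Hickman, Sokal and Wagner \cite{BHSW}]\label{thm:BHSW}
Every $k$-ary theta graph has $\rho\le[1+o(1)]\,k/\log k$. For large $k$, the graph $K_{2,k}$ has chromatic roots
\[
 z=\frac{k}{\log k-\log\log k}\left[1\pm\frac{\pi i}{\log k}+O\!\left(\frac{\log\log k}{\log^2k}\right)\right].
\]
\end{theorem}

Shrock and Tsai \cite{ST} suggested, from examples, that chromatic roots escape to infinity only when many non-overlapping circuits pass through two nonadjacent vertices. This led Sokal \cite{Sokal} to conjecture a bound in terms of {\em maxmaxflow}, the largest number of edge-disjoint paths between two vertices. Jackson and Sokal \cite{JS} bounded the numbers of paths and blocks in terms of maxmaxflow, and Royle and Sokal \cite{RS} proved the conjecture for series-parallel graphs. Bounded maxmaxflow is not a necessary condition either: the roots of $K_{1,1,k}$ are $0$, $1$ and $2$.

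In this paper we give a necessary and sufficient condition for every {\em hereditary} class, that is, every class closed under taking induced subgraphs. Let $\omega(G)$ be the clique number. Let $N_\ell(G)$ be the largest number of induced paths of length $\ell$ (with $\ell$ edges) between two given vertices. Define:
\begin{itemize}
\item $\rho^*(G)$, the maximum of $\rho$ over the nonempty induced subgraphs of $G$;
\item $\gamma(G)$, the least $\gamma\ge1$ such that $N_\ell(G)\le\gamma^{\ell-1}$ for all $\ell\ge1$;
\item $T(G)$, the least $T\ge1$ such that, for all $n$ and all $\ell\ge3$, each $n$-vertex induced subgraph of $G$ has at most $T^\ell n$ induced cycles of length $\ell$.
\end{itemize}
Constants implied by $O(\cdot)$ are absolute throughout. Our main result is the following.

\begin{theorem}\label{thm:main}
For a hereditary class of graphs, the following are equivalent:
\begin{itemize}
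\item[(a)] The chromatic roots of its members form a bounded subset of $\mathbb C$.
\item[(b)] For some $C$, each $n$-vertex member has at most $C^\ell n$ induced cycles of each length $\ell\ge3$.
\item[(c)] For some $C$, each member has clique number at most $C$ and has at most $C^\ell$ induced paths of each length $\ell$ between any two vertices.
\end{itemize}
More precisely, every graph satisfies
\begin{equation}\label{eq:three}
 \rho^*=O(\omega^6\gamma^3),\qquad T=O\big((\rho^*)^2\big),\qquad \omega+\gamma=O(T^6).
\end{equation}
\end{theorem}

\noindent
The proof also shows that a large chromatic root forces a large clique or a theta graph with many paths:

\begin{theorem}\label{thm:theta}
There is an absolute constant $C$ such that, for every $k\ge2$:
\begin{itemize}
\item[(a)] If no induced subgraph of $G$ is $K_k$ or $\Theta^{(s,k)}$ with $s\ge2$, then $\rho(G)\le C^k$.
\item[(b)] If no subgraph of $G$ is a $k$-ary theta graph, then $\rho(G)\le Ck^2/\log k$.
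\end{itemize}
Both bounds are best possible apart from the value of $C$.
\end{theorem}

\noindent
Part (a) confirms the suggestion of Shrock and Tsai in an induced form, with cliques as the necessary exception. Part (b) and Theorem~\ref{thm:BHSW} show that a minor-closed class has bounded chromatic roots if and only if it omits some $K_{2,k}$. Part (b) applies in particular to graphs of maxmaxflow less than $k$, but its hypothesis is much weaker: the diamond hierarchical lattices contain no 4-ary theta graph, yet have unbounded maxmaxflow. Bounds on the chromatic {\em number} in the spirit of (a) are already known; see \cite{BBCD,GH}.

Lastly we consider the {\em corank}, the dimension of the cycle space. Brown \cite{Brown} proved $\rho(G)\le k$ for graphs of corank $k\ge1$. It was conjectured in \cite[Conjectures 6.3 and 6.4]{BHSW} that $K_{2,k+1}$ is extremal for $k\ge4$, and hence that the true maximum is $[1+o(1)]\,k/\log k$. We prove the first conjecture for large $k$, and with it the second.

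\begin{theorem}\label{thm:corank}
For all sufficiently large $k$, every graph $G$ of corank at most $k$ satisfies $\rho(G)\le\rho(K_{2,k+1})$. Equality holds if and only if $K_{2,k+1}$ is a block of $G$.
\end{theorem}

The paper is organized as follows. In Section~\ref{sec:order} we turn a bound on the number of paths into an ordering of the vertices. In Section~\ref{sec:bound} we sum over the colors of the vertices one at a time, using this ordering, and obtain upper bounds on the roots. In Section~\ref{sec:cycles} we prove the converse and complete Theorem~\ref{thm:main}. Sections~\ref{sec:theta} and \ref{sec:corank} contain the proofs of Theorems~\ref{thm:theta} and \ref{thm:corank}. Section~\ref{sec:end} lists some open problems.

\section{Ordering the Vertices}\label{sec:order}

Summing over the color of a vertex creates interactions among its neighbors. We want an order of summation in which each vertex, when its turn comes, has little interaction with those that remain. The requirement is a weighted relative of the generalized coloring numbers of \cite{KY}. We seek a numbering $1,\dots,n$ of the vertices, a number $t>0$, and symmetric weights $M(u,x)\ge0$ on pairs of distinct vertices, such that
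\begin{align}
 M(u,x)&\ge t\quad\text{for every edge $ux$ of $G$},\label{M1}\\
 \sum_{u<v}M(v,u)&\le1\quad\text{for every $v$},\label{M2}
\end{align}
and such that suitable pairs $u,x$ satisfy
\begin{equation}\label{M3}
 M(u,x)\ge\sum_{v>\max(u,x)}M(v,u)M(v,x).
\end{equation}

To treat induced paths and arbitrary paths together, let $F$ be either $G$ or the edgeless graph on $V(G)$. A {\em route} is a sequence of distinct vertices in which no two nonconsecutive terms are adjacent in $F$. Consecutive terms need not be adjacent in $G$.

\begin{proposition}\label{prop:order}
Let $\gamma\ge1$. Suppose that, for each $\ell$, any two vertices are joined by at most $\gamma^{\ell-1}$ paths of $G$ of length $\ell$ that are routes. Put $t=1/(6480\,\omega(F)^2\gamma)$. Then there are a numbering and weights that satisfy \eqref{M1} and \eqref{M2}, and satisfy \eqref{M3} whenever $ux\notin E(F)$.
\end{proposition}

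Put
\[
 \delta=\frac1{2\gamma},\qquad D=18\,\omega(F),\qquad\lambda=10D^2,
\]
so that $t=\delta/\lambda$. Let $X\subseteq V(G)$ carry symmetric weights $m(u,x)\ge0$. The weight of a sequence is the product of the weights of its steps. Let $\Gamma(x,y)$ be the total weight of the routes in $X$ from $x$ to $y$. Call $(X,m)$ {\em tame} if $m\ge\delta$ on the edges of $G[X]$ and $\Gamma(x,y)\le2\delta$ for all $x\ne y$. In that case all weights are at most $2\delta\le1$.

\begin{lemma}\label{lem:light}
If $(X,m)$ is tame and $X\neq\emptyset$, then some $v\in X$ has $\sum_um(v,u)\le D$.
\end{lemma}

\begin{proof}
We use a growth argument of Golod--Shafarevich type, as in \cite{Rosenfeld}. An {\em arc} is an ordered pair of positive weight. The arc $(v,x)$ {\em continues} $(u,v)$ if $u,v,x$ is a route. For as long as possible, delete an arc whose undeleted continuations have total weight less than $8$.

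We claim that no arc survives. Otherwise let $c_j$ be the total weight of the routes made of $j$ surviving arcs, so that $c_1>0$. Extend each such route $v_0,\dots,v_j$ by each surviving continuation $(v_j,v_{j+1})$ of its last arc. The extensions have total weight at least $8c_j$.

If an extension is not a route, then $v_{j+1}$ is equal or $F$-adjacent to some $v_i$ with $i\le j-2$. Take the largest such $i$, and fix the initial segment $v_0,\dots,v_{i+2}$. If $v_{j+1}=v_i$, the tail $v_{i+2},\dots,v_{j+1}$ is a route from $v_{i+2}$ to $v_i$; these tails have total weight at most $1$. Otherwise the tail followed by $v_i$ is such a route, and its added step has weight at least $\delta$; these tails have total weight at most $2$. Hence
\[
 8c_j\le c_{j+1}+3(c_2+\dots+c_j).
\]
By induction $c_{j+1}\ge2c_j$ for every $j$. This is impossible in a finite set, and the claim follows.

Now charge the weight of a pair $\{u,v\}$ to $v$ if $(u,v)$ was deleted before $(v,u)$. Fix $v$, and list the other ends $u_1,u_2,\dots$ of the pairs charged to it in the order in which the arcs $(u_i,v)$ were deleted. When $(u_i,v)$ was deleted, all arcs $(v,u_j)$ with $j>i$ were still present. So the later $u_j$ that are not $F$-adjacent to $u_i$ carry total weight less than $8$. Remove the first vertex of the list together with its non-neighbors in $F$, and repeat. Each round removes weight at most $9$, and the first vertices of the rounds form a clique of $F$. Thus each $v$ is charged at most $9\omega(F)$, and the average of $\sum_um(v,u)$ over $v$ is at most $D$.
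\end{proof}

\begin{lemma}\label{lem:remove}
Let $(X,m)$ be tame and let $\sum_um(v,u)\le D$. On $X-v$ define
\[
 m'(u,x)=\begin{cases}m(u,x)&\text{if }ux\in E(F),\\ m(u,x)+\lambda^{-1}m(u,v)m(v,x)&\text{otherwise.}\end{cases}
\]
Then $(X-v,m')$ is tame.
\end{lemma}

\begin{proof}
It suffices to show that $\Gamma$ does not increase. Expand the $m'$-weight of a route $v_0,\dots,v_r$ in $X-v$, and {\em mark} the steps at which the second summand is chosen. The terms without marks give the $m$-weight of the routes that avoid $v$.

Consider a term with $h\ge1$ marks. Let $i$ be the least index such that $v_iv\in E(F)$ or the step $v_iv_{i+1}$ is marked. Let $j$ be the greatest index such that $v_jv\in E(F)$ or the step $v_{j-1}v_j$ is marked. Then $i<j$, and
\[
 Q=(v_0,\dots,v_i,v,v_j,\dots,v_r)
\]
is a route. (If $j=i+1$, then $v_iv_j$ is marked, so it is not an edge of $F$.)

Fix $Q$ and $h$. On inserting $v$ into each marked step, the portion from $v_i$ to $v_j$ breaks at the visits to $v$ into an initial piece, $h-1$ loops and a final piece. The initial piece is either the single step $v_iv$, or a nontrivial route from $v_i$ followed by a step to $v$. The second kind occurs only if $v_iv\in E(F)$, and its total weight is then at most $2\delta D\le2D\,m(v_i,v)$. So the initial pieces weigh at most $3D\,m(v_i,v)$ in total. Likewise the final pieces weigh at most $3D\,m(v,v_j)$. A loop is a step out of $v$, a possibly trivial route, and a step back, so the loops weigh at most $D^2$. Therefore all terms giving $Q$ together weigh at most
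\[
 \sum_{h\ge1}9D^{2h}\lambda^{-h}=1
\]
times the $m$-weight of $Q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
Start with $X=V(G)$, and with $m=\delta$ on edges and $m=0$ elsewhere. This is tame, since $\sum_{\ell\ge1}\gamma^{\ell-1}\delta^\ell=2\delta$. Remove vertices by the two lemmas, numbering them $n,n-1,\dots,1$. For $u<v$, let $M(v,u)$ be the value of $m(v,u)/\lambda$ at the moment when $v$ is removed. Then \eqref{M1} follows from tameness, \eqref{M2} from $D\le\lambda$, and \eqref{M3} from the definition of $m'$.
\end{proof}

\section{Bounding the Chromatic Roots}\label{sec:bound}

\begin{theorem}\label{thm:elim}
Let $0<t<1$, and suppose that \eqref{M1} and \eqref{M2} hold.
\begin{itemize}
\item[(a)] If \eqref{M3} holds for all nonadjacent pairs, then $\pi(G,q)\ne0$ for $|q|\ge864e^2t^{-3}$.
\item[(b)] If \eqref{M3} holds for all pairs, then $\pi(G,q)\ne0$ for $|q|\ge2304\,t^{-2}/\log(1/t)$.
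\end{itemize}
\end{theorem}

\noindent
Part (a) and Proposition~\ref{prop:order} with $F=G$ give the first estimate in \eqref{eq:three}, because $\omega$ and $\gamma$ do not increase on passing to induced subgraphs.

We shall sum out one vertex at a time and take a logarithm after each summation, in the spirit of decimation arguments in Banach algebras of interactions \cite{Israel}. Our interactions are linear combinations of graphs, so the procedure makes sense for complex $q$.

\subsection{An algebra of graphs}

Fix $q\ne0$. Let $\cA_v$ be the complex vector space with a basis element, or {\em monomial}, $[A]$ for each set $A$ of pairs from $\{1,\dots,v\}$. The product $[A][B]=[A\cup B]$ makes it a commutative algebra with unit $[\emptyset]$, and $\mathbb C=\cA_0\subseteq\dots\subseteq\cA_n$. Regard $A$ as a graph on all $n$ vertices, and define a linear functional by $\langle[A]\rangle=q^{-n}\pi(A,q)$.

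Let $f\mapsto f^\circ$ be the homomorphism $\cA_v\to\cA_{v-1}$ that erases all pairs containing $v$. For $vu\in A$, let $A_u$ be obtained from $A$ by erasing those pairs and adding $\{ux:\ vx\in A,\ x<u\}$. Define linear maps $S_u\colon\cA_v\to\cA_{v-1}$ by $S_u[A]=[A_u]$ if $vu\in A$ and $S_u[A]=0$ otherwise. Put $S=\sum_{u<v}S_u$. Then
\begin{equation}\label{eq:sumout}
 \langle gf\rangle=\langle g\,(f^\circ-q^{-1}Sf)\rangle\qquad(f\in\cA_v,\ g\in\cA_{v-1}).
\end{equation}
It is enough to check this for monomials and positive integers $q$. It then says that the colors forbidden at $v$ are counted by the neighbors $u$ whose color differs from those of all smaller neighbors of $v$.

A vertex is {\em active} in $A$ if it has a smaller neighbor in $A$. Let $\alpha(A)$ be the number of active vertices, and put
\[
 w(A)=2^{\alpha(A)}(1+t)^{|A|}.
\]
Fix $\tau\in\{t,1\}$. Let $\chi_u(A)$ be $1$ if $u$ is active in $A$, $0$ if $u$ is isolated, and $\tau$ otherwise. For $f=\sum c_A[A]$ and $u\ne x$, define
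\[
 \|f\|=\sum|c_A|w(A),\quad \|f\|_u=\sum|c_A|w(A)\chi_u(A),\quad \|f\|_{ux}=\sum|c_A|w(A)\chi_u(A)\chi_x(A).
\]
Erasing pairs from monomials increases none of these. Since $w(A\cup B)\le w(A)w(B)$ and $\chi_u(A\cup B)\le\chi_u(A)+\chi_u(B)$, we have the Leibniz rules
\begin{gather*}
 \|fg\|\le\|f\|\|g\|,\qquad\|fg\|_u\le\|f\|_u\|g\|+\|f\|\|g\|_u,\\
 \|fg\|_{ux}\le\|f\|_{ux}\|g\|+\|f\|_u\|g\|_x+\|f\|_x\|g\|_u+\|f\|\|g\|_{ux}.
\end{gather*}
So if $\Phi$ is a power series with nonnegative coefficients and radius of convergence greater than $\|f\|$, then
\begin{equation}\label{eq:chain}
\begin{aligned}
 \|\Phi(f)\|_u&\le\Phi'(\|f\|)\|f\|_u,\\
 \|\Phi(f)\|_{ux}&\le\Phi'(\|f\|)\|f\|_{ux}+\Phi''(\|f\|)\|f\|_u\|f\|_x.
\end{aligned}
\end{equation}

If $u$ is the $j$th largest neighbor of $v$ in $A$, then $|A_u|\le|A|-j$. In passing from $A$ to $A_u$, the vertex $v$ ceases to be active, and only $u$ can become active. Hence $w(A_u)\le(1+t)^{-j}w(A)$, and so
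\begin{equation}\label{eq:wS}
 w(A_u)\le w(A),\qquad\sum_uw(A_u)\le w(A)/t.
\end{equation}
Also $\chi_x(A_u)\le\chi_x(A)$ for $x\ne u$, while $\chi_u(A_u)\le\chi_u(A)/t$. It follows that $S$ multiplies each of $\|\cdot\|$, $\|\cdot\|_u$ and $\|\cdot\|_{ux}$ by at most $3/t$.

\subsection{Summing out one vertex}

Let $E_v$ be the set of edges of $G$ inside $\{1,\dots,v\}$. Starting from $W_n=0$, we construct $W_v\in\cA_v$ such that
\begin{equation}\label{eq:inv}
 q^{-n}\pi(G,q)=\langle[E_v]\,e^{W_v}\rangle.
\end{equation}
If the construction reaches $v=0$, then $\pi(G,q)=q^ne^{W_0}\ne0$.

Given $W_v$, let $U=U_v$ be the sum of its terms in which $v$ is not isolated. Put
\[
 h=[E_v\setminus E_{v-1}],\qquad f=h\,e^{U-U^\circ},\qquad Y=q^{-1}Sf.
\]
Since $f^\circ=1$, formula \eqref{eq:sumout} turns the right side of \eqref{eq:inv} into $\langle[E_{v-1}]\,e^{W_v-U+U^\circ}(1-Y)\rangle$. If $\|Y\|<1$, put $L=-\sum_{j\ge1}Y^j/j$, and let $W_{v-1}$ be obtained from
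\[
 (W_v-U)+U^\circ+L
\]
by erasing all edges of $G$ from its monomials. This erasure is a homomorphism, and it has no effect after multiplication by $[E_{v-1}]$. So \eqref{eq:inv} holds for $v-1$.

For $u<v$, define
\[
 \xi_{vu}=\|U_v\|_u+\begin{cases}\tau&\text{if }vu\in E(G),\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:step}
Suppose that $\|U_v\|\le a$ and that $\eps:=216e^{2a}/(t|q|)\le\frac14$. Then $\|Y\|\le\frac12$, and for distinct $u,x<v$,
\[
 \|W_{v-1}\|_{ux}\le\|W_v\|_{ux}-\tfrac14\|U_v\|_{ux}+\eps\,\xi_{vu}\xi_{vx}.
\]
\end{lemma}

\begin{proof}
By \eqref{M1} and \eqref{M2}, the star $h$ has at most $1/t$ edges, so $\|h\|\le2e<6$. No $u<v$ is active in it. Since $v$ is active in every term of $U$, each seminorm of $U^\circ$ is at most half that of $U$. The Leibniz rules and \eqref{eq:chain} now give
\begin{equation}\label{eq:f}
 \|f\|\le6e^{2a},\qquad\|f\|_u\le12e^{2a}\xi_{vu},\qquad\|f\|_{ux}\le24e^{2a}(\|U\|_{ux}+\xi_{vu}\xi_{vx}).
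\end{equation}
Multiplying by $3/(t|q|)$, we obtain
\[
 \|Y\|\le\tfrac{\eps}{12},\qquad\|Y\|_u\le\tfrac\eps6\xi_{vu},\qquad\|Y\|_{ux}\le\tfrac\eps3(\|U\|_{ux}+\xi_{vu}\xi_{vx}).
\]
By \eqref{eq:chain} again,
\[
 \|L\|_{ux}\le2\|Y\|_{ux}+4\|Y\|_u\|Y\|_x\le\eps(\|U\|_{ux}+\xi_{vu}\xi_{vx}).
\]
Add to this $\|W_v-U\|_{ux}=\|W_v\|_{ux}-\|U\|_{ux}$ and $\|U^\circ\|_{ux}\le\frac12\|U\|_{ux}$.
\end{proof}

For $x<u$ we have $\|W_u\|_{ux}=\|U_u\|_x$. So if the lemma applies to every $v>u$, summation over $v$ gives
\begin{equation}\label{eq:tele}
 \|U_u\|_x+\frac14\sum_{v>u}\|U_v\|_{ux}\le\eps\sum_{v>u}\xi_{vu}\xi_{vx}\qquad(x<u).
\end{equation}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:elim}(a)]
Take $\tau=1$ and $a=1$, so that $\eps\le t^2/4$. We show by downward induction that
\[
 \|U_v\|\le1,\qquad\xi_{vx}\le2M(v,x)/t\quad(x<v).
\]
Assume this for all $v>u$. If $x<u$ is not adjacent to $u$, then \eqref{eq:tele} and \eqref{M3} give $\xi_{ux}=\|U_u\|_x\le M(u,x)$. Every monomial of $U_u$ contains a pair $ux$ of this kind, because edges of $G$ have been erased. Hence $\|U_u\|\le1$ by \eqref{M2}. If $x$ is adjacent to $u$, then $\xi_{ux}\le\|U_u\|+1\le2M(u,x)/t$ by \eqref{M1}. Thus the construction reaches $W_0$.
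\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elim}(b)]
Take $\tau=t$ and $a=\frac18\log(1/t)$. The hypothesis reads $|q|\ge288/(at^2)$, and therefore
\[
 \eps e^{2a}\le\tfrac34a\sqrt t\le\tfrac14.
\]
We show by downward induction that
\begin{equation}\label{eq:hyp}
 \|U_v\|\le a,\qquad\|U_v\|_x\le4\eps M(v,x)\quad(x<v).
\end{equation}
Assume this for all $v>u$. For these $v$ we have $\xi_{vx}\le2M(v,x)$, and $\xi_{vx}\le4\eps M(v,x)$ if $vx\notin E(G)$. By \eqref{M3}, the right side of \eqref{eq:tele} is at most $4\eps M(u,x)$. This proves the second part of \eqref{eq:hyp} for $u$. Put
\[
 B_v=t^{-2}M(v,u)\sum_{x<u}M(v,x).
\]
From \eqref{eq:tele}, \eqref{M3} and \eqref{M2} we also get
\begin{equation}\label{eq:sums}
 \sum_{v>u}\sum_{x<u}\|U_v\|_{ux}\le16\eps,\qquad\sum_{v>u}B_v\le t^{-2}.
\end{equation}

It remains to bound $\|U_u\|$. Let $|g|_u$ be the part of $\|g\|$ that comes from monomials in which $u$ is active. It obeys the same Leibniz and chain rules as $\|g\|_u$, it does not increase under erasure, and $\|U_u\|=|W_u|_u$. Consider the step at which $v>u$ is summed out. There $|f|_u\le12e^{2a}|U|_u$. We claim that
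\begin{equation}\label{eq:Su}
 |S_uf|_u\le|f|_u+48B_v+24e^{2a}t^{-2}\sum_{x<u}\|U\|_{ux}.
\end{equation}

{\em Case 1: $v$ is adjacent in $G$ both to $u$ and to some $x<u$.} By \eqref{M1}, $B_v\ge1$ and $t^{-1}\sum_{x\le u}M(v,x)\le2B_v$. Let $U'$ be the sum of the terms of $U$ that contain a pair $vx$ with $x\le u$. Then
\[
 \|U'\|\le t^{-1}\sum_{x\le u}\|U\|_x\le8\eps B_v.
\]
The map $S_u$ is unchanged if we first apply the homomorphism that erases all pairs $vy$ with $y>u$. That homomorphism annihilates $(U-U')-(U-U')^\circ$. Hence $S_uf=S_u(he^{U'-U'^\circ})$, and by \eqref{eq:wS},
\[
 |S_uf|_u\le6e^{2\|U'\|}\le6\big(1+2e^{2a}\|U'\|\big)\le30B_v.
\]

{\em Case 2: otherwise.} Now $\xi_{vu}\xi_{vx}\le8\eps M(v,u)M(v,x)$ for every $x<u$. If $u$ is active in $A_u$ but not in $A$, then $A$ contains $vu$ and some $vx$ with $x<u$, so that $\chi_u(A)\chi_x(A)\ge t^2$. Thus $|S_uf|_u\le|f|_u+t^{-2}\sum_{x<u}\|f\|_{ux}$, and \eqref{eq:f} gives \eqref{eq:Su}.

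The maps $S_y$ with $y\ne u$ do not make $u$ active, so \eqref{eq:wS} gives $|Sf|_u\le t^{-1}|f|_u+|S_uf|_u$. Since $|L|_u\le2|Y|_u$ and $48e^{2a}/(t|q|)\le\frac12$, we conclude that
\[
 |L|_u\le\frac12|U|_u+\frac2{|q|}\Big(48B_v+24e^{2a}t^{-2}\sum_{x<u}\|U\|_{ux}\Big).
\]
Moreover $|W_{v-1}|_u\le|W_v|_u-\frac12|U|_u+|L|_u$. Summing over $v>u$ and using \eqref{eq:sums}, we find
\[
 \|U_u\|\le\frac{2(48+384\,\eps e^{2a})}{|q|t^2}\le\frac{288}{|q|t^2}\le a.\qedhere
\]
\end{proof}

\noindent{\bf Remark.} For $K_{2,k}$ with $k\ge4$, number the two vertices of degree $k$ first. Take $t=k^{-1/2}$, with $M=t$ on edges, $M(1,2)=1$ and $M=0$ elsewhere. Part (b) then gives $\rho=O(k/\log k)$, which is the correct order by Theorem~\ref{thm:BHSW}.

\section{Induced Cycles and Induced Paths}\label{sec:cycles}

We now prove the other two estimates in \eqref{eq:three}. A power sum of the chromatic roots is a linear combination of counts of small connected subgraphs (see \cite{CF}), and induced cycles occur among these. Their contribution might be cancelled by that of other subgraphs. We show that this cannot happen in all induced subgraphs at once.

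We need two classical inequalities. Markov's inequality states that $|g'(1)|\le\ell^2\max_{[-1,1]}|g|$ for a real polynomial $g$ of degree at most $\ell$; our use of it follows \cite{FHKL}. Bonami's inequality \cite[Chapter~9]{OD} states that $\mathbb Eg^4\le9^\ell(\mathbb Eg^2)^2$ for a real multiaffine polynomial $g$ of degree at most $\ell$ in independent uniform signs. By H\"older's inequality it implies $\mathbb E|g|\ge3^{-\ell}(\mathbb Eg^2)^{1/2}$.

\begin{proposition}\label{prop:holes}
With $R=\rho^*(G)+1$, we have $T(G)\le256R^2$.
\end{proposition}

\begin{proof}
Let $G$ have $n$ vertices, and fix $\ell\ge3$. For $X\subseteq V(G)$, let $p(X)$ be the coefficient of $q^{-(\ell-1)}$ in $\log[q^{-|X|}\pi(G[X],q)]$. It equals $-\sum_iz_i^{\ell-1}/(\ell-1)$, summed over the chromatic roots of $G[X]$. So $|p(X)|\le nR^{\ell-1}$.

By Whitney's expansion, the logarithm is that of $\sum_B(-1)^{|B|}q^{-r(B)}$, where $B$ runs over the edge sets of $G[X]$ and $r(B)$ is the size of a spanning forest of $B$. Expand the logarithm, and let $\phi(A)$ collect the products of nonempty sets $B$ whose union is $A$. Since $r$ is subadditive, $\phi(A)$ is divisible by $q^{-r(A)}$. Since the logarithm is additive over components, M\"obius inversion shows that $\phi(A)=0$ for disconnected $A$. Only connected sets $A$ with at most $\ell$ vertices therefore contribute to $p(X)$. Hence
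\[
 p(X)=\sum_{Z\subseteq X}b(Z),\qquad\text{where $b(Z)=0$ for $|Z|>\ell$}.
\]

Suppose that $Z$ induces an $\ell$-cycle. This cycle has chromatic polynomial $(q-1)^\ell+(-1)^\ell(q-1)$, and its proper induced subgraphs are forests. So $p(X)+|E(G[X])|/(\ell-1)$ is $0$ for $X\subsetneq Z$ and $(-1)^\ell$ for $X=Z$. As $\ell\ge3$, M\"obius inversion gives $b(Z)=(-1)^\ell$.

The real multiaffine polynomial
\[
 f(x)=\sum_Zb(Z)\prod_{v\in Z}\frac{1+x_v}2
\]
has degree at most $\ell$ and takes the values $p(X)$ at the corners of $[-1,1]^{V(G)}$. It is therefore bounded by $nR^{\ell-1}$ on the whole cube. At a corner $x$, multiply the coordinates with $x_v\partial_vf(x)>0$ by a common variable and apply Markov's inequality. Do the same with the remaining coordinates. This gives
\[
 \sum_v|\partial_vf(x)|\le2\ell^2nR^{\ell-1}.
\]
If $v$ lies on $c_v$ induced $\ell$-cycles, then $\partial_vf$ has at least $c_v$ coefficients of modulus $2^{-\ell}$. At a random corner we thus have $\mathbb E|\partial_vf|\ge6^{-\ell}\sqrt{c_v}$. So some vertex has
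\[
 c_v\le4\ell^4\,36^\ell R^{2\ell-2}\le(256R^2)^\ell.
\]
The same holds in every nonempty induced subgraph. Deleting such vertices one at a time proves the proposition.
\end{proof}

Next we pass from induced paths to induced cycles and theta graphs. Write $N_\ell=N_\ell(G)$ and $\omega=\omega(G)$, and put
\[
 g=\max_{\ell\ge2}\,(\ell^4N_\ell)^{1/(\ell-1)}.
\]
Then $\gamma(G)\le\max(1,g)$. Choose $\ell$ attaining the maximum, and choose two vertices joined by a family $\mathcal P$ of $N_\ell$ induced paths of length $\ell$. The factor $\ell^4$ forces these paths to be spread out.

\begin{lemma}\label{lem:spread}
There is an absolute constant $C_0$ with the following property. If $k\ge2$ and $g\ge C_0k^{16}\omega(N_2+1)$, then $k$ independent uniformly random members of $\mathcal P$ form an induced $\Theta^{(\ell,k)}$ with probability at least $\frac12$.
\end{lemma}

\begin{proof}
We have $N_i\le g^{i-1}/i^4$ for all $i\ge1$, with equality for $i=\ell$. Let $P=p_0\cdots p_\ell$ and $P'=p'_0\cdots p'_\ell$ be independent random members of $\mathcal P$, with $p_0=p'_0$. Below, $1\le i,j\le\ell-1$. Put
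\[
 \eta_i=\Big(\frac1i+\frac1{\ell-i}\Big)^4\le16,\qquad\beta=\Big(\frac{16\,\omega(N_2+1)}g\Big)^{1/2}.
\]
We may assume $\beta\le1$. We need three estimates.

First, for any vertex $v$,
\begin{equation}\label{eq:atom}
 \Pr(p_i=v)\le N_iN_{\ell-i}/N_\ell\le\eta_i/g.
\end{equation}

Second, the probability $\theta$ that $p_i$ is adjacent to $p'_j$ is at most $\beta$. To see this, take two independent copies $y,y'$ of $p_i$. Consider the event that both are adjacent to $p'_j$ but $yy'$ is not an edge. The Motzkin--Straus theorem \cite{MS} says that two independent identically distributed vertices are adjacent with probability at most $1-1/\omega$. Applying it within the neighborhood of $p'_j$, and then using convexity, shows that our event has probability at least $\theta^2/\omega$. On the other hand, the event requires that $y=y'$, or that $p'_j$ be one of at most $N_2$ common neighbors of two nonadjacent vertices. By \eqref{eq:atom} its probability is at most $16(N_2+1)/g$. So $\theta\le\beta$.

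Third, for a vertex $v\notin P'$, call $p'_j$ {\em extreme for $v$} if it is the first or last neighbor of $v$ along $P'$, or if $j\in\{1,\ell-1\}$. For fixed $v$, the probability that $v\notin P'$ and $p'_j$ is extreme for $v$ is at most $2\eta_j$. This is trivial for $j\in\{1,\ell-1\}$, where $\eta_j\ge1$. If $p'_j$ is the last neighbor, then $vp'_j\cdots p'_\ell$ is an induced path. There are at most $N_{\ell-j+1}$ choices for it, and then at most $N_j$ choices for $p'_0\cdots p'_j$. Finally $N_jN_{\ell-j+1}/N_\ell\le\eta_j$. The case of the first neighbor is symmetric.

Let $B_{ij}$ be the event that either $p_i=p'_j$, or the interiors of $P$ and $P'$ are disjoint and $p_ip'_j$ is an edge each of whose ends is extreme for the other. The three estimates give
\[
 \Pr(B_{ij})\le\min(3\eta_i,3\eta_j,2\beta)\le3\beta^{1/4}(\eta_i\eta_j)^{3/8}.
\]
Since $\sum_i\eta_i^{3/8}\le2\sum_{i\ge1}(2/i)^{3/2}<15$, the probability that some $B_{ij}$ occurs is at most $675\beta^{1/4}$.

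We claim that some $B_{ij}$ occurs whenever the interiors meet or are joined by an edge. This is clear if they meet or if $\ell=2$. Otherwise, suppose first that $p_{\ell-1}$ has a neighbor in the interior of $P'$. It is not adjacent to $p_0$, so its first neighbor $p'_j$ is interior, and $B_{\ell-1,j}$ occurs. The same applies to $p'_{\ell-1}$. In the remaining case, take an edge $p_ip'_j$ between the interiors with $i+j$ maximal. Neither end is adjacent to $p_\ell$, so each is the last neighbor of the other. This proves the claim.

Thus $k$ random paths fail to form an induced $\Theta^{(\ell,k)}$ with probability at most $675\binom k2\beta^{1/4}$. This is at most $\frac12$ when $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The three estimates in \eqref{eq:three} give (c)$\Rightarrow$(a), (a)$\Rightarrow$(b) and (b)$\Rightarrow$(c) respectively. Only the third remains to be proved.

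Counting triangles in a largest clique gives $\binom\omega3\le T^3\omega$, so $\omega=O(T^{3/2})$. Among the common neighbors of two nonadjacent vertices, each pair yields a triangle or an induced 4-cycle. Hence $\binom{N_2}2\le(T^3+T^4)(N_2+2)$, and $N_2=O(T^4)$.

Consequently either $g=O(T^6)$, or Lemma~\ref{lem:spread} applies with $k=2$. In the latter case the paths of $\mathcal P$ cover at most $2\ell N_\ell$ vertices and form at least $N_\ell^2/4$ induced cycles of length $2\ell$. Therefore $N_\ell\le8\ell T^{2\ell}$. This gives $g^{\ell-1}\le8\ell^5T^{2\ell}$, and so $g=O(T^4)$.
\end{proof}

\section{Graphs without Generalized Theta Subgraphs}\label{sec:theta}

\begin{proof}[Proof of Theorem~\ref{thm:theta}(a)]
Suppose that $G$ has no induced $\Theta^{(s,k)}$ with $s\ge2$. The common neighbors of two nonadjacent vertices contain no independent set of size $k$. So the Erd\H os--Szekeres bound on Ramsey numbers gives $N_2+1\le\binom{\omega+k-1}{k-1}$. By Lemma~\ref{lem:spread}, $g<C_0k^{16}\omega(N_2+1)$. Hence, by \eqref{eq:three},
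\begin{equation}\label{eq:poly}
 \rho(G)=O\bigg(k^{48}\omega^9\binom{\omega+k-1}{k-1}^{3}\bigg).
\end{equation}
For $\omega<k$ this is at most $C^k$.

For sharpness, take a graph on $n=\lfloor2^{k/2}\rfloor$ vertices with no clique or independent set of size $k$ \cite{Erdos}. It has no induced $\Theta^{(s,k)}$ with $s\ge2$. By Tur\'an's theorem its average degree is at least $n/k-1$. The $n$ chromatic roots sum to the number of edges, so one of them has modulus at least $(n/k-1)/2$.
\end{proof}

\noindent{\bf Remark.} For fixed $k$, the bound \eqref{eq:poly} is polynomial in the clique number. For example, $k=2$ shows that graphs with no induced even cycle have $\rho=O(\omega^{12})$.

\begin{proof}[Proof of Theorem~\ref{thm:theta}(b)]
Let $n_\ell$ be the largest number of paths of length $\ell$, induced or not, between two vertices. By Menger's theorem, for any two vertices there is a set of fewer than $k$ other vertices that meets all paths of length at least $2$ between them. So $n_1\le1$, and
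\[
 n_\ell\le k\sum_{i=1}^{\ell-1}n_in_{\ell-i}\qquad(\ell\ge2).
\]
Comparison with the Catalan recurrence gives $n_\ell\le(4k)^{\ell-1}$. Apply Proposition~\ref{prop:order} with $F$ edgeless and $\gamma=4k$, and then Theorem~\ref{thm:elim}(b). This gives $\rho(G)=O(k^2/\log k)$.

For sharpness, let $G_m$ be obtained from $K_m$ by replacing each edge with $m$ paths of length $2$. Two original vertices are separated by their $m$ common neighbors and the other $m-2$ original vertices. All remaining vertices have degree $2$. So $G_m$ has no $(2m-1)$-ary theta subgraph. We show that for all large $m$ it has a chromatic root of modulus greater than $m^2/(6\log m)$. The argument is by normal families, as in \cite{SokalDense}.

Write $(q)_j=q(q-1)\cdots(q-j+1)$. Classifying colorings by the partition $\sigma$ that they induce on the original vertices gives
\[
 \pi(G_m,q)=q^m(q-2)^{m\binom m2}Z_m,\qquad Z_m=\sum_\sigma q^{-m}(q)_{|\sigma|}\,e^{J\kappa(\sigma)}.
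\]
Here $|\sigma|$ is the number of parts, $\kappa(\sigma)$ is the number of pairs within parts, and $J=m\log\frac{q-1}{q-2}$. Put $q=m^2/(\zeta\log m)$ with $|\zeta|<6$. For large $m$, the function $Z_m$ is analytic in $\zeta$ and equals $1$ at $\zeta=0$. Since $mJ=[1+o(1)]\,\zeta\log m$, we have $|Z_m|\le e^{O(m\log m)}$.

Suppose that $Z_m$ has no zero in this disc for infinitely many $m$. The functions $(m\log m)^{-1}\log Z_m$ vanish at $0$, and their real parts are uniformly bounded above. So a subsequence converges locally uniformly to an analytic function $\psi$.

For real $\zeta>0$ and large $m$, the weights $q^{-m}(q)_{|\sigma|}$ describe a random partition: each successive vertex joins any given existing part with probability $1/q$, and otherwise starts a new part. Joining raises $\kappa$ by at most $m$. Hence
\[
 1\le Z_m\le(1+me^{mJ}/q)^m=\big(1+m^{\zeta-1+o(1)}\big)^m.
\]
Thus $\psi=0$ on $(0,1)$, and so $\psi$ vanishes identically. But at $\zeta=5$ the one-part partition gives $Z_m\ge q^{-m}e^{J\binom m2}$, whence $\psi(5)\ge\frac52-2>0$. This is a contradiction.
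\end{proof}

\section{The Largest Chromatic Root for Corank $k$}\label{sec:corank}

Theorem~\ref{thm:corank} needs sharper estimates than those above. They are available because a 2-connected graph of corank $k$ has few vertices of large degree. We fix the colors of these vertices and treat the rest by the polymer expansion of \cite{Sokal}.

Let $H\subseteq V(G)$, and let $\sigma$ be a partition of $H$. For $C\subseteq V(G)\setminus H$, let $f_\sigma(C)$ be the number of parts of $\sigma$ that have a neighbor in $C$. Put
\[
 Z_\sigma=\sum_{A\subseteq E(G-H)}(-1)^{|A|}\prod_C\big(q-f_\sigma(C)\big),
\]
where $C$ runs over the components of $(V(G)\setminus H,A)$. By inclusion--exclusion, $Z_\sigma$ counts the extensions of a coloring of $H$ with color classes $\sigma$. Thus
\begin{equation}\label{eq:hubs}
 \pi(G,q)=\sum_\sigma(q)_{|\sigma|}Z_\sigma,
\end{equation}
summed over the partitions of $H$ into independent sets. Denote the partition into singletons by $0$, and put $\nu(\sigma)=\sum_{x\notin H}[f_0(\{x\})-f_\sigma(\{x\})]$.

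\begin{lemma}\label{lem:pinned}
Suppose that the vertices outside $H$ have degree at most $D$, where $D\ge1$, and that at most $b$ edges leave $H$. If $|q|/D$ exceeds a suitable absolute constant, then $Z_0\ne0$ and
\[
 Z_\sigma/Z_0=\exp\big[\nu(\sigma)/q+O(bD/|q|^2)\big].
\]
\end{lemma}

\begin{proof}
Let $X=V(G)\setminus H$. Given weights $\zeta(C)$ on nonempty sets, let $\Xi(X)$ be the sum of $\prod\zeta(C)$ over all families of disjoint nonempty subsets of $X$. The Koteck\'y--Preiss theorem \cite{KP} says the following. If $\sum_{C\ni x}|\zeta(C)|e^{a|C|}\le a$ for every $x$, then $\Xi(X)\ne0$, and $\Xi(X\setminus C)/\Xi(X)$ is the exponential of a number of modulus at most $a|C|$.

We have $Z_\sigma=q^{|X|}\Xi(X)$ for the weights
\[
 \zeta_\sigma(\{x\})=-\frac{f_\sigma(\{x\})}q,\qquad\zeta_\sigma(C)=\mu(C)\,\frac{q-f_\sigma(C)}{q^{|C|}}\quad(|C|\ge2).
\]
Here $\mu(C)$ is the sum of $(-1)^{|A|}$ over the connected spanning edge sets $A$ of $G[C]$. By Penrose's inequality, $|\mu(C)|$ is at most the number of spanning trees of $G[C]$. At most $(eD)^{r-1}$ subtrees of $G[X]$ with $r$ vertices contain a given vertex. (For both facts see \cite[Section~4]{Sokal}.) Also $f_\sigma(C)\le D|C|$. Summing a geometric series verifies the Koteck\'y--Preiss condition with some $a=O(D/|q|)\le1$. It holds for $\zeta_0$ and $\zeta_\sigma$, and hence along the segment between them.

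The derivative of $\log\Xi(X)$ along this segment is
\[
 \sum_C[\zeta_\sigma(C)-\zeta_0(C)]\,\frac{\Xi(X\setminus C)}{\Xi(X)}.
\]
The singletons contribute $\nu(\sigma)/q+O(bD/|q|^2)$, since $\nu(\sigma)\le b$. For larger sets, $f_0(C)-f_\sigma(C)$ is at most the number of edges from $H$ to $C$. So their contribution has modulus at most $b\sum_{r\ge2}(eD)^{r-1}(e/|q|)^r=O(bD/|q|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corank}]
The chromatic roots of a graph are those of its blocks. So let $G$ be 2-connected, of corank at most $k$, with a chromatic root $q$ such that $|q-1|\ge\rho(K_{2,k+1})$. We must show that $G=K_{2,k+1}$. All terms $o(\cdot)$ refer to $k\to\infty$ and are uniform in $G$ and $q$.

Theorem~\ref{thm:BHSW} gives $k/|q|\le\log k-\log\log k+o(1)$. Therefore
\begin{equation}\label{eq:qlarge}
 |q|\ge[1-o(1)]\,k/\log k,\qquad e^{k/|q|}\le[1+o(1)]\,|q|.
\end{equation}
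All degrees are at least $2$, and
\begin{equation}\label{eq:degs}
 \sum_x(\deg x-2)\le2k-2.
\end{equation}

{\em Step 1: two vertices have almost $k$ common neighbors.} Let $H$ be the set of vertices of degree greater than $D=k^{0.9}$, and put $h=|H|$. By \eqref{eq:degs}, $h\le3k^{0.1}$, and at most $3k$ edges leave $H$. So the error term in Lemma~\ref{lem:pinned} is $o(1)$. The edges leaving $H$ form a subgraph of corank at most $k$, which gives
\begin{equation}\label{eq:nu}
 \nu(\sigma)\le\sum_{x\notin H}\max\big(f_0(\{x\})-1,\,0\big)\le k+h.
\end{equation}

Divide \eqref{eq:hubs} by $(q)_hZ_0$. The term $\sigma=0$ becomes $1$. There are at most $h^{2r}$ partitions with $h-r$ parts, and each gives a term of modulus at most $[1+o(1)]\,|q|^{-r}e^{\nu(\sigma)/|q|}$. By \eqref{eq:qlarge} and \eqref{eq:nu}, the terms with $r\ge2$ sum to $O(h^4/|q|)=o(1)$.

A partition with $r=1$ merges one pair, and $\nu$ counts the common neighbors of that pair outside $H$. The pairs with $\nu\le0.6k$ contribute $O(h^2|q|^{-0.4})=o(1)$. At most one pair has $\nu>0.6k$, since the values of $\nu$ for two different pairs add up to at most the sum in \eqref{eq:nu}.

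As $\pi(G,q)=0$, there must be a nonadjacent pair $u,v$ with $e^{\nu/|q|}\ge[1-o(1)]\,|q|$. By \eqref{eq:nu} this implies $|q|=o(k)$, and by \eqref{eq:qlarge} it implies $\nu\ge k-o(|q|)$. Let $c$ be the total number of common neighbors of $u$ and $v$. Since $K_{2,c}$ has corank $c-1$, the integer $j=k+1-c$ satisfies $0\le j=o(|q|)$.

\smallskip
{\em Step 2: the rest of the graph has little effect.} Rewrite \eqref{eq:degs} as
\[
 (\deg u-c)+(\deg v-c)+\sum_{x\ne u,v}(\deg x-2)\le2j.
\]
If $j=0$, this forces $G=K_{2,k+1}$. So suppose $j\ge1$. Delete the common neighbors of $u$ and $v$ that have degree $2$. In the remaining graph, $u$ and $v$ have $c'\le2j$ common neighbors, and Lemma~\ref{lem:pinned} applies with $H=\{u,v\}$ and $b=D=4j$. Each deleted vertex has $q-1$ available colors if $u$ and $v$ agree, and $q-2$ if they differ. Put $\Lambda(z)=\log\frac{z-1}{z-2}=z^{-1}+O(|z|^{-2})$. Then the equation $\pi(G,q)=0$ becomes
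\[
 1-q=\exp\big[(c-c')\Lambda(q)+c'/q+O(j^2/|q|^2)\big]=e^{c^*\Lambda(q)},
\]
for a complex number $c^*=c+O(j^2/|q|)$. Thus $k+1-c^*=[1+o(1)]\,j$.

\smallskip
{\em Step 3: moving to a larger root of $K_{2,k+1}$.} Let $\kappa$ run along the segment from $c^*$ to $k+1$, and solve
\[
 \frac d{d\kappa}\log(z-1)=\frac{(z-2)\Lambda(z)}{\kappa+z-2},\qquad z(c^*)=q.
\]
While $|z-q|\le|q|/2$, the right side is $[1+o(1)]/k$. The segment has length $o(k)$, so the solution exists along all of it. Its final value $z_1$ satisfies
\[
 \log|z_1-1|-\log|q-1|=[1+o(1)]\,j/k>0.
\]
Differentiation shows that $e^{\kappa\Lambda(z)}/(z-1)$ is constant along the solution. Hence $e^{(k+1)\Lambda(z_1)}=1-z_1$, and $z_1$ is a zero of
\[
 \pi(K_{2,k+1},z)=z(z-1)(z-2)^{k+1}+z(z-1)^{k+1}.
\]
But $|z_1-1|>|q-1|\ge\rho(K_{2,k+1})$, a contradiction.
\end{proof}

\noindent{\bf Remark.} A $k$-ary theta graph has corank $k-1$. So for large $k$, the graph $\Theta^{(2,k)}$ is the unique $k$-ary theta graph that maximizes $\rho$. This was proved for $3\le k\le8$, and conjectured in general, in \cite{BHSW}.

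\section{Concluding Remarks}\label{sec:end}

\subsection{Bounds in terms of induced paths}

Theorem~\ref{thm:main} shows that $\rho^*$, $T$ and $\omega+\gamma$ are polynomially related, but we have not tried to optimize the exponents. Our proof gives only $\rho^*\ge c\gamma^{1/12}$ as a lower bound. The graph $K_{2,k}$ has $\gamma=k$, and we expect it to be the worst case up to a constant factor:

\begin{conjecture}
There is a constant $c>0$ such that $\rho^*(G)\ge c\,\gamma(G)/\log\gamma(G)$ whenever $\gamma(G)\ge2$.
\end{conjecture}

\subsection{Extremal graphs}

The proof of Theorem~\ref{thm:corank} is asymptotic, and we have not computed a threshold for $k$. The assertion of \cite{BHSW} that $K_{2,k+1}$ is extremal for {\em every} $k\ge4$ thus remains open for finitely many values of $k$. It would also be interesting to find the best constant in Theorem~\ref{thm:theta}(b), and to decide whether the graphs $G_m$ attain it asymptotically.

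\begin{thebibliography}{99}

\bibitem{BR} F. Bencs and G. Regts, Improved bounds on the zeros of the chromatic polynomial of graphs and claw-free graphs, arXiv:2505.04366.

\bibitem{BBCD} R. Bourneuf, M. Buci\'c, L. Cook and J. Davies, On polynomial degree-boundedness, arXiv:2311.03341.

\bibitem{Brown} J.I. Brown, Chromatic polynomials and order ideals of monomials, Discrete Math. {\bf189} (1998), 43--68.

\bibitem{BHSW} J.I. Brown, C. Hickman, A.D. Sokal and D.G. Wagner, On the chromatic roots of generalized theta graphs, J. Combin. Theory Ser. B {\bf83} (2001), 272--297; arXiv:math/0012033.

\bibitem{CF} P. Csikv\'ari and P.E. Frenkel, Benjamini--Schramm continuity of root moments of graph polynomials, European J. Combin. {\bf52} (2016), 302--320.

\bibitem{Erdos} P. Erd\H os, Some remarks on the theory of graphs, Bull. Amer. Math. Soc. {\bf53} (1947), 292--294.

\bibitem{FHKL} Y. Filmus, H. Hatami, N. Keller and N. Lifshitz, On the sum of the $L_1$ influences of bounded functions, Israel J. Math. {\bf214} (2016), 167--192.

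\bibitem{GH} A. Gir\~ao and Z. Hunter, Induced subdivisions in $K_{s,s}$-free graphs with polynomial average degree, arXiv:2310.18452.

\bibitem{Israel} R.B. Israel, Banach algebras and Kadanoff transformations, in {\em Random Fields (Esztergom, 1979)}, Vol.~II, North-Holland, 1981.

\bibitem{JS} B. Jackson and A.D. Sokal, Maxmaxflow and counting subgraphs, Electron. J. Combin. {\bf17} (2010); arXiv:math/0703585.

\bibitem{KY} H.A. Kierstead and D. Yang, Orderings on graphs and game coloring number, Order {\bf20} (2003), 255--264.

\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, Comm. Math. Phys. {\bf103} (1986), 491--498.

\bibitem{MS} T.S. Motzkin and E.G. Straus, Maxima for graphs and a new proof of a theorem of Tur\'an, Canad. J. Math. {\bf17} (1965), 533--540.

\bibitem{OD} R. O'Donnell, {\em Analysis of Boolean Functions}, Cambridge University Press, 2014.

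\bibitem{Rosenfeld} M. Rosenfeld, Another approach to non-repetitive colorings of graphs of bounded degree, Electron. J. Combin. {\bf27} (2020), P3.43.

\bibitem{RS} G.F. Royle and A.D. Sokal, Linear bound in terms of maxmaxflow for the chromatic roots of series-parallel graphs, SIAM J. Discrete Math. {\bf29} (2015); arXiv:1307.1721.

\bibitem{ST} R. Shrock and S.-H. Tsai, Ground-state degeneracy of Potts antiferromagnets: homeomorphic classes with noncompact $W$ boundaries, Physica A {\bf265} (1999), 186--223.

\bibitem{Sokal} A.D. Sokal, Bounds on the complex zeros of (di)chromatic polynomials and Potts-model partition functions, Combin. Probab. Comput. {\bf10} (2001), 41--77.

\bibitem{SokalDense} A.D. Sokal, Chromatic roots are dense in the whole complex plane, Combin. Probab. Comput. {\bf13} (2004), 221--261.

\end{thebibliography}

\end{document}
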